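# A priori bounds for the dynamic fractional $\Phi^4$ model in every dimension and the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that the dynamic fractional $\Phi^4$ model comes down from infinity in every dimension $d$ and for every exponent $s>d/4$, on tori and on $\mathbb R^d$. Earlier bounds covering the full subcritical regime were confined to $s\le1$, where a maximum principle is available. We replace that principle by a Liouville theorem for the noiseless equation. The stochastic estimates are proved rather than assumed. Outside a discrete set of values of $s$ we identify the optimal tail exponent $4-d/s$. On the torus we deduce global well-posedness.

## 1. Introduction

This paper concerns the large field behaviour of the equation
$$\mathscr L\varphi:=(\partial_t+(-\Delta)^s)\varphi=-\varphi^3+\xi\qquad\text{on }\ \mathbb R_+\times\mathbb T^d_L. \tag{1.1}$$
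Here $\xi$ is space-time white noise and $\mathbb T^d_L$ is the torus of side $L\in[1,\infty]$, with $\mathbb T^d_\infty=\mathbb R^d$. The equation is subcritical exactly when $\gamma_0:=2s-d/2>0$, that is, when $s>d/4$.

Let $\xi_\varepsilon$ be the noise mollified at scale $\varepsilon\in(0,1]$. The renormalised equation is
$$\mathscr L\varphi=F[\varphi]:=-\varphi^3+\sum_{(i,k)\in\mathcal R}c_{i,k}\,\partial^k\varphi+\xi_\varepsilon, \tag{1.2}$$
where $\mathcal R=\{(i,k): i\ge1,\ k\in\mathbb N^d,\ 2i\gamma_0+|k|\le2s\}$. The constants $c_{i,k}$ depend on $\varepsilon$ and $L$ and are fixed in Section 2.1. For $d\le4$ they amount to a mass counterterm.

We write $v=\varphi-Z$ for the Da Prato–Debussche remainder, where $Z$ is the explicit stationary polynomial in the noise defined in Section 2.3. A smooth function is *tame* if each of its derivatives grows more slowly than every positive power of $|x|$, locally uniformly in time. We call $s$ *resonant* if $2s/(4s-d)$ is an odd integer. Our main result is the following.

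**Theorem 1.1.** *Let $d\ge1$, $s>d/4$ and $\nu>0$. Put $\alpha=4-d/s$, or take any $\alpha\in(0,4-d/s)$ if $s$ is resonant. There are constants $C,c>0$, independent of $\varepsilon$ and $L$, and a random variable $\mathfrak M$, depending only on the noise and on $\varepsilon,L$, with the following property. Almost surely, every tame solution of (1.2) on $(0,T]\times\mathbb R^d$ with $T\le1$ satisfies*
$$|v(t,x)|\le\max\big\{Ct^{-1/2},\ \mathfrak M\,(1+|x|)^\nu\big\}, \tag{1.3}$$
*and $\mathbb P(\mathfrak M>M)\le C\exp(-cM^\alpha)$ for all $M\ge0$.*

**Theorem 1.2.** *Let $d\ge1$, $s>d/4$ and $L<\infty$.*

1. *For $v_0\in C(\mathbb T^d_L)$, equation (1.2) with $\varphi(0)=Z(0)+v_0$ has a unique global solution. As $\varepsilon\to0$, $Z$ converges in probability as a space-time distribution, and $v$ converges in probability in $C([0,T]\times\mathbb T^d_L)$ for every $T$. The limits do not depend on the mollifier.*
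2. *Suppose $s$ is not resonant. There are $C,c>0$ such that for $M\ge C$ and $\varepsilon\le cM^{-1/s}$, with probability at least $\exp(-CM^{4-d/s})$, every smooth solution on $(0,1]\times\mathbb T^d_L$ satisfies $\sup_{[1/2,1]\times\mathbb T^d_L}|v|\ge M$.*

The closest earlier result is [EW24, Theorem 1.1], by Esquivel and Weber. It gives a bound of the form (1.3) for $d=3$, $L=1$ and $s\in(3/4,1)$, in terms of a model whose construction is assumed. Granting the expected chaos estimates for that model, it yields tail exponents below $4-3/s$. Theorem 1.1 removes the restrictions on $s$, on the dimension and on the volume, and it assumes nothing about a model. By Theorem 1.2 its tail exponent is optimal for non-resonant $s$. We use flow equations instead of regularity structures, so the statement of [EW24] about abstract models is not formally a special case of ours.

The measure associated with (1.1) for $d=3$ was introduced in [BMS03]. For $s=1$, local solutions were constructed in [Hai14] and global bounds were proved in [MW17, MW20]. The full subcritical regime for the heat operator with rougher noise is treated in [CMW23]. Chevyrev and Gubinelli [CG25] cover a large class of coercive equations for the heat operator by a scaling argument, and they list nonlocal equations as an open problem. Duch, Gubinelli and Rinaldi [DGR23] construct the measure on $\mathbb R^3$ for $s\in(3/4,1]$; see also [DG26] for $d=2$.

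Both [EW24] and [DGR23] name the failure of the maximum principle as the obstacle to $s>1$, and hence to every dimension $d\ge4$. In that range Duch [Duc21] constructed solutions on the torus up to a possible explosion time. To our knowledge, global bounds up to criticality were not known there.

As in [MW20, CMW23, EW24], we treat small and large scales separately. For small scales we use the effective force of [Duc21] and the remainder equation of [DGR23]. We estimate the effective force with a Malliavin derivative instead of cumulants, an idea that comes from [LOTT24, HS24]. For large scales we zoom in at a point where the bound almost fails, as in [PQS07, CG25]. This produces a bounded ancient solution of $\mathscr Lu=-u^3$. The main new ingredient, Theorem 3.1, says that such a solution vanishes whenever $s>d/4$. Its proof controls level sets by the energy dissipation. A related idea is used for a focusing equation in [GOX26].

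We do not prove uniqueness of the limit on $\mathbb R^d$, and we do not study the invariant measure.

### 1.1. Notation

For $z=(t,x)$ we set $|z|=|t|^{1/2s}+|x|$, $\langle z\rangle=1+|z|$ and $\mu z=(\mu^{2s}t,\mu x)$. The triangle inequality holds up to a constant. We put $\bar d=d+2s$, and $|l|=2sl_0+l_1+\dots+l_d$ for $l\in\mathbb N^{1+d}$. Functions on the torus are viewed as periodic functions, and kernels as convolution operators. The mollifier is smooth, compactly supported, non-negative and even in $x$, and it is rescaled parabolically. Implicit constants depend only on $d,s,\alpha,\nu$ and on the choices made in this subsection, unless we say otherwise.

**Fractional heat kernel.** The kernel $p_t$ of $e^{-t(-\Delta)^s}$ has integral one and satisfies $|\partial^kp_1(x)|\lesssim(1+|x|)^{-d-2s-|k|}$. Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty)$. Set $S_0=0$ and
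$$S_\mu(t,x)=\mathbb 1_{t>0}\big(1-\chi(t/\mu^{2s})\big)p_t(x),\qquad J_\mu(t,x)=\mu^{-2s}\chi'(t/\mu^{2s})\,p_t(x).$$
A dot denotes $\partial_\mu$. Integration by parts in time gives
$$S_\mu\mathscr L=1-J_\mu,\qquad\dot S_\mu\mathscr L=-\dot J_\mu. \tag{1.4}$$
The kernels $J_\mu$, $\mu\dot J_\mu$, $\mu^{1-2s}\dot S_\mu$ and $\mu^{2s}\mathscr LJ_\mu$ all have the form $\mu^{-\bar d}\psi(\mu^{-1}z)$. In each case $\psi$ is smooth, is supported in $1/2\le t\le1$, and has all its derivatives $O((1+|x|)^{-d-2s})$.

**Parameters.** Let $n_0\ge-1$ be the largest odd integer with $n_0\gamma_0\le s$. Equality holds exactly when $s$ is resonant. Put $\gamma'=\alpha s/2\le\gamma_0$. We may assume that $\alpha$ is close to $4-d/s$. We then choose $\gamma<\beta<\gamma'$ so close to $\gamma_0$ that
$$n_0\gamma'<s<(n_0+2)\gamma,\qquad2\gamma>\gamma_0,\qquad2i\gamma+|k|>2s\ \text{ for }(i,k)\notin\mathcal R. \tag{1.5}$$
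Fix a non-integer $\theta\in(0,2s)$ with $\theta>2s-2\gamma$. Put $\kappa=\min\{\gamma,\ s,\ (n_0+2)\gamma-s\}$ and fix an integer $N\ge2s/\kappa$. Define
$$j_0=(2N+1)(n_0+2),\qquad j_1=4N+1+4Ns/\kappa,\qquad j_2=j_1+4N.$$
Decreasing $\nu$ strengthens (1.3), so we assume $j_2\nu\le\theta$. Finally, $\nu_0=\kappa\nu/(sj_0)$.

## 2. Renormalised Solution

### 2.1. The effective force

Give $\xi_\varepsilon$ noise degree $1$ and $c_{i,k}$ noise degree $2i$. Following [Duc21], define a formal series $\bar F_\mu$ by
$$\bar F_\mu[u]=F\big[u+S_\mu\bar F_\mu[u]\big].$$
Let $F^{m,n}_\mu$ be its part that is $m$-linear in $u$ and has noise degree $n$. It vanishes unless the total degree $m+n$ is odd. In particular
$$F^{0,1}_\mu=\xi_\varepsilon,\qquad F^{1,0}_\mu=0,\qquad F^{3,0}_\mu[u]=-u^3.$$
Each $F^{m,n}_\mu$ is a finite sum over trees with at most $(m+n-1)/2$ inner vertices and with $S_\mu$ on the edges. It therefore preserves tameness, uniformly in $\mu\le1$ for fixed $\varepsilon$.

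Differentiating the defining relation in $\mu$ and in $u$ gives the flow equation
$$\partial_\mu\bar F_\mu[u]=D\bar F_\mu[u]\,\dot S_\mu\bar F_\mu[u]. \tag{2.1}$$
We fix the counterterms by the BPHZ conditions
$$\mathbb E\,F^{1,2i}_1[x^k](0)=0,\qquad(i,k)\in\mathcal R. \tag{2.2}$$
These make sense because $|k|<2s$. They determine the $c_{i,k}$ recursively, since $F^{1,2i}_1-\sum_kc_{i,k}\partial^k$ involves only counterterms with a smaller first index.

One finds $c_{1,k}=0$ for $k\ne0$, and $c_{i,k}=0$ for odd $|k|$ by symmetry. For $i\ge2$ the condition $(i,k)\in\mathcal R$ forces $|k|<d/2$. So only $k=0$ occurs when $d\le4$. Replacing the zeros in (2.2) by fixed numbers changes only the constants below. For $s\le d/2$ this allows an arbitrary mass.

Let $F_\mu=\sum_{m+n\le2N+1}F^{m,n}_\mu$. Then $F_0=F$, and $F_\mu[u](t,\cdot)$ depends only on the values of $u$ at times in $[t-N\mu^{2s},t]$. By (2.1),
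$$H_\mu:=DF_\mu\,\dot S_\mu F_\mu-\partial_\mu F_\mu$$
consists of the terms of $DF_\mu\dot S_\mu F_\mu$ whose total degree lies between $2N+3$ and $4N+1$.

For a tame solution $\varphi$ of (1.2), put $R_\mu=\mathscr L\varphi-F_\mu[J_\mu\varphi]$. Then $R_0=0$, and (1.4) gives
$$R_\mu=\int_0^\mu\Big(H_\eta[J_\eta\varphi]+DF_\eta[J_\eta\varphi]\,\dot S_\eta R_\eta\Big)\,d\eta. \tag{2.3}$$

### 2.2. Bounds on the effective force

Let $P_\mu=(1-\mu^{4s}\partial_t^2)(1-\mu^2\Delta)$, and let $K^g_\mu$ be the kernel of $P_\mu^{-g}$. For an $m$-linear map $V$, let $V^{\mu,g}(z;y_1,\dots,y_m)$ be its kernel convolved with $K^g_\mu$ in each of the $m+1$ variables. Then
$$\int\psi\,V[u_1,\dots,u_m]=\int P^g_\mu\psi(z)\;V^{\mu,g}(z;y)\prod_jP^g_\mu u_j(y_j)\,dy\,dz. \tag{2.4}$$
Put $w_\mu(z)=(1+|z|/\mu)^\theta$ and $w_\mu(y)=\max_jw_\mu(y_j)$, with $w_\mu(y)=1$ if $m=0$. Define
$$[V]_{\mu,g}(z)=\int|V^{\mu,g}(z;y)|\,w_\mu(y-z)\,dy,\qquad h_\ell(\mu)=\max\{(\mu/\ell)^\gamma,(\mu/\ell)^{\gamma'}\}.$$
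Let $\mathcal G(\ell,\delta)$ be the event that
$$[F^{m,n}_\mu]_{\mu,g}(z)\le\mu^{(m-3)s}\big(\delta\,h_\ell(\mu)\,\langle z\rangle^{\nu_0}\big)^n \tag{2.5}$$
for all $\mu\in(0,1]$, all $z\in\mathbb R^{1+d}$, and all $n\ge1$ with $m+n\le2N+1$. This event grows as $\ell$ decreases.

**Proposition 2.1.** *There are $g\in\mathbb N$ and $c>0$ such that $[F^{m,0}_\mu]_{\mu,g}\lesssim\mu^{(m-3)s}$ and*
$$\mathbb P\big(\mathcal G(\ell,\delta)^c\big)\lesssim\ell^{-\bar d}\exp\big(-c\,\delta^2\ell^{-2\gamma'}\big)\qquad\text{for }\delta\in(0,1],\ \ell\le\ell_0(\delta),$$
*uniformly in $\varepsilon$ and $L$.*

*Let $\tilde F$ be built from a second mollification at scale $\tilde\varepsilon$. Let $\mathfrak d$ be the smallest number such that $F-\tilde F$ satisfies (2.5) with the right-hand side multiplied by $\mathfrak d$. For fixed $\ell$ and $\delta$, $\mathfrak d\to0$ in probability as $\varepsilon,\tilde\varepsilon\to0$.*

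The proof is in Appendix A. We fix this $g$ until then.

Put $|u|_\mu=\sum_l\mu^{|l|}|\partial^lu|$, where all entries of $l$ are at most $2g$. For a positive function $B$ and a time interval $I$ we write
$$u=O_\mu(B)\ \text{ if }\ |u|_\mu\lesssim B,\qquad\qquad f=O^*_\mu(B)\ \text{ if }\ \Big|\int f\psi\Big|\lesssim\int B\,|\psi|_\mu.$$
The first bound is required on $I\times\mathbb R^d$, and the second for all test functions supported there. The notion $O_\mu$ gets weaker as $\mu$ decreases, and $O^*_\mu$ gets weaker as $\mu$ increases. The bound $|f|\lesssim B$ implies $f=O^*_\mu(B)$.

Below, $B$ is always a multiple of a power of $\langle z\rangle$ or of $1+|x-x_*|$, and the exponents in any product add up to at most $\theta$. We also allow an extra time-dependent factor that varies by a bounded ratio over the time windows of length $(N+1)\mu^{2s}$ involved.

**Lemma 2.2.** *Let $\mu\le1$.*

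1. *If $f=O^*_\mu(B)$, then $J_\mu f$, $\mu\dot J_\mu f$ and $\mu^{1-2s}\dot S_\mu f$ are $O_\mu(B)$.*
2. *If $[F^{m,n}_\mu]_{\mu,g}\lesssim B_0$ and $u_j=O_\mu(B_j)$, then $F^{m,n}_\mu[u_1,\dots,u_m]=O^*_\mu(B_0\cdots B_m)$.*

*The conclusions hold after removing from $I$ an initial interval of length $\mu^{2s}$ and $N\mu^{2s}$ respectively. The second also holds for differences of two such maps.*

**Proof.** For the first claim, use the derivatives of the kernels as test functions. This is legitimate because $\theta<2s$.

For the second, split $\psi$ into pieces of duration $\mu^{2s}$. For each piece, the $u_j$ matter only on a slab of duration at most $(N+1)\mu^{2s}$. Extend them from this slab to all times by Seeley's extension [See64], which preserves the bounds. Now apply (2.4) together with $\prod_jB_j(y_j)\lesssim w_\mu(y-z)\prod_jB_j(z)$. $\square$

### 2.3. Da Prato–Debussche remainder

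For odd $n$ define $f^1=\xi_\varepsilon$, $Z^n=S_1f^n$ and
$$f^n=-\sum_{n_1+n_2+n_3=n}Z^{n_1}Z^{n_2}Z^{n_3}+\sum_{(i,k)\in\mathcal R,\ 2i<n}c_{i,k}\,\partial^kZ^{n-2i}\qquad(n\ge3). \tag{2.6}$$
We set $Z=\sum_{n\le n_0}Z^n$. These are the terms of the Wild expansion with non-positive homogeneity $n\gamma_0-s$. In particular $Z=0$ when $s>d/2$. The defect of $Z$ at scale $\mu$ is
$$E_\mu=F_\mu[J_\mu Z]-\mathscr LZ.$$

**Lemma 2.3.** *Let $\delta\le1$ and $\ell^{2s}\le\delta^{n_0+4}$. Put $B=\langle z\rangle^{j_0\nu_0}$. On $\mathcal G(\ell,\delta)$ we have, for $\mu\le\ell$ and $r=\mu/\ell$,*
$$J_\mu Z=O_\mu(\mu^{-s}\delta r^\kappa B),\qquad E_\mu=O^*_\mu(\mu^{-2s}\ell^{-s}\delta^{n_0+2}r^\kappa B), \tag{2.7}$$
$$E_\ell=f^{n_0+2}+O^*_\ell(\ell^{-3s}\delta^{n_0+4}B). \tag{2.8}$$
*If two mollifications both lie in $\mathcal G(\ell,\delta)$, the differences of $J_\mu Z$ and of $E_\mu$ satisfy (2.7) with an extra factor $\mathfrak d$.*

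**Proof.** *Step 1.* Let $Y^n_\mu=(S_1-S_\mu)f^n$, and consider the formal series $\bar f=\sum_nf^n$ and $\bar Y_\mu=\sum_nY^n_\mu$. The series $\bar R_\mu=\bar f-\bar F_\mu[\bar Y_\mu]$ vanishes at $\mu=0$ by (2.6). By (2.1) it satisfies $\partial_\mu\bar R_\mu=D\bar F_\mu[\bar Y_\mu]\dot S_\mu\bar R_\mu$. The operator $D\bar F_\mu[\bar Y_\mu]$ raises the noise degree by at least two, so $\bar R_\mu=0$ by induction on the degree. Hence
$$f^n=\sum_{n'+n_1+\dots+n_m=n}F^{m,n'}_\mu[Y^{n_1}_\mu,\dots,Y^{n_m}_\mu], \tag{2.9}$$
where every $n_j\le n-2$.

*Step 2.* Put $A_\mu=\delta h_\ell(\mu)\langle z\rangle^{\nu_0}$. We claim that for $n\le n_0$ and $\mu\le1$,
$$f^n=O^*_\mu(\mu^{-3s}A_\mu^n),\qquad Y^n_\mu=O_\mu(\mu^{-s}A_\mu^n). \tag{2.10}$$
The first bound follows from (2.9), Lemma 2.2 and the second bound in lower degrees. The second follows from the first, because $Y^n_\mu=\int_\mu^1\dot S_\eta f^n\,d\eta$, $A_\eta\le(\eta/\mu)^{\gamma'}A_\mu$ for $\eta\ge\mu$, and $n\gamma'<s$.

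*Step 3.* Let $f$ and $Y_\mu$ be the sums of $f^n$ and $Y^n_\mu$ over $n\le n_0$, and let $q=J_1f$. By (2.10), $q=O_1(\delta\ell^{-s}\langle z\rangle^{n_0\nu_0})$. By (1.4), $J_\mu Z=Y_\mu+S_\mu q$ and $\mathscr LZ=f-q$. This gives the first bound in (2.7). Next,
$$E_\mu=\big(F_\mu[Y_\mu]-f\big)+\big(F_\mu[Y_\mu+S_\mu q]-F_\mu[Y_\mu]\big)+q.$$
The last two summands are $O^*_\mu(\ell^{-s}B)$, and $\ell^{-s}\le\mu^{-2s}\ell^{-s}\delta^{n_0+4}r^\kappa$.

By (2.9), the first summand consists of $f^{n_0+2}$ and of terms of noise degree at least $n_0+4$. A term of noise degree $n$ is $O^*_\mu(\mu^{-3s}(\delta r^\gamma)^nB)$. Since $(n_0+2)\gamma-s\ge\kappa$, we obtain (2.7) and (2.8).

All these expressions are multilinear, so the bounds on differences follow by telescoping. $\square$

## 3. Liouville Theorem

This section is deterministic. We write $\Lambda=(-\Delta)^s$, and $\|\cdot\|$ denotes the norm of $L^2(\mathbb R^d)$.

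**Theorem 3.1.** *Let $s>d/4$. If $u$ is bounded and continuous on $(-\infty,0]\times\mathbb R^d$ and $\mathscr Lu=-u^3$ in the sense of distributions, then $u=0$.*

The proof uses a localised energy. Since $s>d/4$, we can fix $\mathsf b\in(d/2,2s)$. Set $\phi(x)=(1+|x|^2)^{-\mathsf b/2}$, which lies in $L^2$. Put $A=(1-\Delta)^s$, $\sigma=(2s-1)_+$ and
$$\mathcal E(u)=\tfrac12\|\phi u\|^2_{H^s}+\tfrac14\int\phi^2u^4.$$
The first lemma describes the error caused by the weight.

**Lemma 3.2.** *The operator $T=\phi\Lambda\phi^{-1}-A$ satisfies $\|TU\|\lesssim\|U\|_{H^\sigma}$ and $|\langle U,TU\rangle|\lesssim\|U\|^2_{H^{\sigma/2}}$.*

For $s>1$ we have $\sigma>s$, so the energy does not control this error. The second lemma shows that the dissipation does, up to a logarithm.

**Lemma 3.3.** *Let $u\in C_b^\infty(\mathbb R^d)$, $f=\Lambda u+u^3$ and $\mathfrak L=\log(2+\|u\|_\infty)$. Then*
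$$\mathcal E(u)^{3/2}\lesssim1+\|\phi f\|^2,\qquad\qquad\|\phi u\|^2_{H^{2s}}\lesssim\mathfrak L\,\big(1+\|\phi f\|^2\big). \tag{3.1}$$

### 3.1. Proof of Lemmas 3.2 and 3.3

Fix $\chi_0\in C_c^\infty(\mathbb R^d)$ equal to one near the origin.

**Proof of Lemma 3.2.** Write $\Lambda=\Lambda_0+\Lambda_1$, where $\Lambda_0$ has symbol $\chi_0(\zeta)|\zeta|^{2s}$. The kernel of $\Lambda_0$ is $O((1+|x|)^{-d-2s})$, and $\phi(x)/\phi(y)\lesssim(1+|x-y|)^{\mathsf b}$ with $\mathsf b<2s$. So $\phi\Lambda_0\phi^{-1}$ is bounded on $L^2$.

The kernel $\mathsf k$ of $\Lambda_1$ is $O(|x|^{-d-2s})$ near the origin and decays rapidly at infinity. For an integer $j>2s$, expand
$$\frac{\phi(x)}{\phi(y)}=\sum_{|k|<j}\frac{\partial^k\phi(y)}{k!\,\phi(y)}(x-y)^k+O\big(|x-y|^j(1+|x-y|)^{\mathsf b}\big).$$
The remainder contributes an operator bounded on $L^2$. The term $k=0$ gives $\Lambda_1$, which differs from $A$ by a Fourier multiplier of order $2s-2$. Each other term is multiplication by a function in $C_b^\infty$ followed by convolution with $x^k\mathsf k$, which is a multiplier of order $2s-|k|\le2s-1$. Both bounds follow. $\square$

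**Proof of Lemma 3.3.** Put $U=\phi u$, so that
$$AU+TU+\phi u^3=\phi f. \tag{3.2}$$

*Step 1. (Energy)* Test (3.2) with $U$. By Lemma 3.2 and interpolation, using $\sigma/2<s$, we get $\mathcal E\lesssim\|U\|\,\|\phi f\|+\|U\|^2$. Since $\phi\in L^2$, we have $\|U\|\lesssim\mathcal E^{1/4}$. This proves the first bound.

*Step 2. (A pointwise bound)* We claim that $\|\phi f\|\le1$ implies $|u(0)|\le C_0$, with $C_0=C_0(d,s)$.

Let $\mathsf B$ be the kernel with symbol $(1-\chi_0(\zeta))|\zeta|^{-2s}$. Then
$$u=\check\chi_0*u+\mathsf B*(f-u^3).$$
Both kernels decay rapidly. By Young's inequality they map polynomially weighted $L^p$ to polynomially weighted $L^{p'}$ whenever $0\le1/p-1/p'<2s/d$.

Fix $0<\epsilon<2s/d-1/2$. The term $\mathsf B*f$ is bounded in a weighted $L^\infty$ space. By Step 1, $u$ is bounded in a weighted $L^4$ space. Suppose $u$ is bounded in a weighted $L^p$ space with $p\ge4$, and let $1/p'=(1/p-\epsilon)_+$. Then $3/p-1/p'\le1/2+\epsilon<2s/d$, so $u$ is bounded in a weighted $L^{p'}$ space. After finitely many steps $p'=\infty$, which proves the claim.

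*Step 3. (Level sets)* Let $\rho\le1$ and $\Phi_\rho=\rho^{-d}\phi(\cdot/\rho)^2$. Apply Step 2 to $\rho^su(x+\rho\,\cdot)$. It shows that
$$|u(x)|>C_0\rho^{-s}\quad\Longrightarrow\quad\rho^{6s}\,(\Phi_\rho*f^2)(x)>1.$$
Since $2\mathsf b>d$, we have $\Phi_\rho*\phi^2\lesssim\phi^2$ uniformly in $\rho\le1$. Chebyshev's inequality therefore gives
$$\int\phi^2\,\mathbb 1_{|u|>h}\lesssim h^{-6}\|\phi f\|^2\qquad\text{for }h\ge C_0.$$
Integrating against $h^5\,dh$ up to $\|u\|_\infty$ yields $\|\phi u^3\|^2\lesssim\mathfrak L(1+\|\phi f\|^2)$.

The second bound in (3.1) now follows from (3.2), Lemma 3.2 and interpolation, using $\sigma<2s$. $\square$

### 3.2. Proof of the Liouville theorem

**Proof of Theorem 3.1.** By (1.4), $u=J_1u-S_1(u^3)$. The operator $S_1$ gains any number smaller than $2s$ of spatial Hölder derivatives. By iteration, all spatial derivatives of $u$ and of $\partial_tu$ are bounded and continuous.

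Let $U=\phi u$, $\mathsf D=\|\partial_tU\|^2$ and $\mathfrak L=\log(2+\sup|u|)$. Equation (3.2) holds with $f=-\partial_tu$. Hence
$$\frac{d\mathcal E}{dt}=-\mathsf D-\langle\partial_tU,TU\rangle\le-\tfrac12\mathsf D+C\|U\|^2_{H^\sigma}.$$
By Lemma 3.3, $\|U\|^2\lesssim(1+\mathsf D)^{1/3}$ and $\|U\|^2_{H^{2s}}\lesssim\mathfrak L(1+\mathsf D)$. Interpolation gives $\|U\|^2_{H^\sigma}\lesssim\mathfrak L(1+\mathsf D)^\vartheta$ for some $\vartheta<1$. With $j=1/(1-\vartheta)$ we obtain
$$\frac{d\mathcal E}{dt}\le-\tfrac14\mathsf D+C\mathfrak L^j\le-c\,\mathcal E^{3/2}+C\mathfrak L^j.$$
Since $\mathcal E$ is bounded on $(-\infty,0]$, this forces $\mathcal E\lesssim\mathfrak L^j$ at all times.

Now apply this bound to the solution $R^su(R^{2s}t,Rx)$, for large $R$. For every $t\le0$ it gives
$$\int\phi(x/R)^2\,u(t,x)^4\,dx\le C_u\,R^{d-4s}(\log R)^j.$$
Let $R\to\infty$ and use $d<4s$. $\square$

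## 4. A Priori Estimates

The proofs of the lemmas in this section are collected in Section 4.4.

### 4.1. Small scales estimates

Fix $\lambda,\delta\in(0,1]$, an interval $I=[t_0,t_1]$ and a point $x_*$. Write $\omega(x)=(1+|x-x_*|)^\nu$ and $r=\mu/\lambda$. For periodic solutions we also allow $\omega=1$.

**Assumption 4.1.** *For all $\mu\le\lambda$ we have, on $I$,*
$$[F^{m,n}_\mu]_{\mu,g}\lesssim\mu^{(m-3)s}(\delta r^\kappa\omega)^n,\qquad J_\mu Z=O_\mu(\mu^{-s}\delta r^\kappa\omega),\qquad E_\mu=O^*_\mu(\mu^{-2s}\lambda^{-s}\delta^{n_0+2}r^\kappa\omega).$$

Suppose $\ell$ is small in terms of $\delta$, and recall that $j_0\nu_0=\kappa\nu/s\le\nu$. By Lemma 2.3, the assumption holds on $\mathcal G(\ell,\delta)$ whenever
$$I\subset[0,1],\qquad\lambda^s\le\ell^s(1+|x_*|)^{-\nu}. \tag{4.1}$$
If $L<\infty$, then by periodicity it also holds with $\lambda=\ell$ and $\omega=1$ on any $I\subset[0,T]$, with constants depending on $L$ and $T$.

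Put $N_1=4(N+2)$ and $I_\mu=[t_0+N_1\mu^{2s},t_1]$.

**Lemma 4.2.** *There is $a_0>0$ with the following property. Let Assumption 4.1 hold, and let*
$$\delta\le a\le a_0,\qquad\max\{\delta^{n_0+2},a^{2N+1}\}\le b\le a.$$
*Let $\varphi$ be a tame solution on $I$ with $|v|\le b\lambda^{-s}\omega$. Then for $\mu\le\lambda$, on $I_\mu$,*
$$\mathscr Lv=E_\mu+O^*_\mu\big(a^2b\,\lambda^{-s}\mu^{-2s}r^\kappa\omega^{j_2}\big). \tag{4.2}$$
*If $b=a$ and $\delta=a^5$, then for $t\ge t_0+2N_1\lambda^{2s}$,*
$$\mathscr Lv=-(J_\lambda v)^3+O^*_\lambda\big(a^5\lambda^{-3s}\omega^{j_2}\big). \tag{4.3}$$
*Suppose in addition that $\omega=1$ and that $(\tilde F,\tilde Z,\tilde v)$ satisfy the same hypotheses. Suppose also that the differences of the quantities in Assumption 4.1 obey its bounds with an extra factor $\mathfrak d$. Then on $I_\mu$,*
$$\mathscr L(v-\tilde v)=O^*_\mu\Big(a^2\big(a\lambda^{-s}\mathfrak d+\sup_I|v-\tilde v|\big)\,\mu^{-2s}r^\kappa\Big). \tag{4.4}$$

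### 4.2. Large scales estimates

The next lemma takes the place of the maximum principle.

**Lemma 4.3.** *The following holds for all sufficiently small $a$. Let $\lambda^s\le a^2$ and $I=[t_*-a^{-3}\lambda^{2s},t_*]$, and let Assumption 4.1 hold with $\delta=a^5$. If $\varphi$ is a tame solution with $|v|\le a\lambda^{-s}\omega$ on $I$, then $|v(t_*,x_*)|\le\frac14a\lambda^{-s}$.*

**Proof of Theorem 1.1.** Fix $a$ as in Lemma 4.3 and put $\delta=a^5$. Fix $\ell_0$ so small that $\ell_0^s\le a$ and that Proposition 2.1 and Lemma 2.3 apply for $\ell\le\ell_0$. We claim that on $\mathcal G(\ell,\delta)$, for such $\ell$ and for every $t'\in(0,T)$,
$$|v(t,x)|\le\mathfrak m(t,x):=\max\big\{(a(t-t'))^{-1/2},\ \ell^{-s}(1+|x|)^\nu\big\}\qquad\text{for }t\in(t',T].$$

By tameness, $\Gamma=\sup|v|/\mathfrak m$ is finite. Suppose $\Gamma>1$. Choose $z_*=(t_*,x_*)$ with $|v(z_*)|>\frac12\Gamma\mathfrak m(z_*)$, and define $\lambda$ by $a\lambda^{-s}=2\Gamma\mathfrak m(z_*)$. Then
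$$\lambda^s\le a\ell^s(1+|x_*|)^{-\nu}\le a^2,\qquad a^{-3}\lambda^{2s}\le\tfrac14(t_*-t').$$
So (4.1) holds for the interval $I$ of Lemma 4.3. On that interval $\mathfrak m\le2\mathfrak m(z_*)\omega$, and hence $|v|\le a\lambda^{-s}\omega$. Lemma 4.3 gives $|v(z_*)|\le\frac12\Gamma\mathfrak m(z_*)$, a contradiction. This proves the claim.

Let $t'\to0$. We obtain (1.3) with
$$\mathfrak M=\inf\{\ell^{-s}:\ \ell\le\ell_0\text{ and }\mathcal G(\ell,\delta)\text{ holds}\}.$$
For $M\ge\ell_0^{-s}$, Proposition 2.1 gives $\mathbb P(\mathfrak M>M)\lesssim M^{\bar d/s}\exp(-c\delta^2M^{2\gamma'/s})$. Since $2\gamma'/s=\alpha$, the tail bound follows. $\square$

### 4.3. Global solutions and optimality

Here $L<\infty$, $\omega=1$ and $\lambda=\ell$. Constants may depend on $L$ and $T$.

**Lemma 4.4.** *Let $t_1-t_0\le\lambda^{2s}$. Let $u$ be periodic, continuous on $I$ and smooth for $t>t_0$. Suppose that for a constant $B$ and all $\mu\le\lambda$ we have $\mathscr Lu=O^*_\mu(B\mu^{-2s}r^\kappa)$ on $I_\mu$. Then $|u(t)-p_{t-t_0}*u(t_0)|\lesssim B$ on $I$.*

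**Proof of Theorem 1.2(1).** The counterterms have order less than $2s$. So for $\varepsilon>0$ the equation is a classical semilinear parabolic equation in $C(\mathbb T^d_L)$. Its solution is unique, is smooth for $t>0$, and exists as long as it stays bounded. By Theorem 1.1, applied on overlapping unit time intervals, it is global.

Fix a small $a$ and put $\delta=a^5$. Take $\ell$ small, with $a\ell^{-s}\ge4\|p_1\|_{L^1}\|v_0\|_\infty$, and work on $\mathcal G(\ell,\delta)$. As long as $|v|\le a\ell^{-s}$ and $t\le\ell^{2s}$, the bound (4.2) (with $t_0\downarrow0$) and Lemma 4.4 give
$$|v|\le\big(\tfrac14+Ca^2\big)\,a\ell^{-s}.$$
By continuity, $|v|\le a\ell^{-s}$ on $[0,\ell^{2s}]$. Together with Theorem 1.1, this shows that $\sup_{[0,T]}|v|$ is bounded in probability, uniformly in $\varepsilon$.

Now take two mollifications. For $\ell$ small, with probability close to one uniformly in $\varepsilon$ and $\tilde\varepsilon$, both lie in $\mathcal G(\ell,\delta)$ and $|v|,|\tilde v|\le a\ell^{-s}$ on $[0,T]$. On each interval $I$ of length at most $\ell^{2s}$, the bound (4.4) and Lemma 4.4 give
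$$\sup_I|v-\tilde v|\le C\|(v-\tilde v)(t_0)\|_\infty+Ca^2\Big(a\ell^{-s}\mathfrak d+\sup_I|v-\tilde v|\Big).$$
Absorb the last term and iterate over finitely many intervals. This yields $\sup_{[0,T]}|v-\tilde v|\le C_\ell\,\mathfrak d$, and $\mathfrak d\to0$ in probability by Proposition 2.1.

Finally, the first bound in (2.10) at $\mu=1$ holds for differences with an extra factor $\mathfrak d$. This gives the convergence of $Z=S_1\sum_{n\le n_0}f^n$. $\square$

**Proof of Theorem 1.2(2).** Here $\gamma'=\gamma_0$. Put $n=n_0+2$, $z_*=(1,0)$ and $X=J_\ell f^n(z_*)$. This is a polynomial of degree $n$ in $\xi$.

*Step 1. (A Cameron–Martin direction)* Let $\zeta$ be smooth, positive on $(-2,0)$ and zero elsewhere. Let $\mathfrak h$ be the periodisation of $\ell^{-3s}\mathfrak h_0(\ell^{-1}(z-z_*))$, where $\mathfrak h_0(t,x)=\zeta(t)\chi_0(x/R)$. For small $\ell$ we have $\|\mathfrak h\|^2_{L^2}=C_R\,\ell^{-2\gamma_0}$.

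The coefficient of $\sigma^n$ in the polynomial $\sigma\mapsto\mathbb EX(\xi+\sigma\mathfrak h)$ is obtained from (2.6) by replacing $\xi$ with $\mathfrak h$ and dropping the counterterms. By scaling it equals $\ell^{-3s}\mathsf x$, where $\mathsf x$ is the same expression at unit scale with input the mollified periodisation of $\mathfrak h_0$. Let $R\to\infty$, $R\ell\to0$ and $\varepsilon/\ell\to0$. By dominated convergence, $\mathsf x$ tends to its value for the space-independent input $\zeta$. For that input, induction in (2.6) shows that $f^n$ has the strict sign $(-1)^{(n-1)/2}$ on $(-2,0)$.

We may therefore fix $R$ such that $|\mathsf x|\ge c$ whenever $\ell$ and $\varepsilon/\ell$ are small.

*Step 2. (A lower bound for $X$)* Let $\sigma_0\in(0,1)$. By Step 1 there is $\sigma\in[0,\sigma_0]$ with $|\mathbb EX(\xi+\sigma\mathfrak h)|\ge c\sigma_0^n\ell^{-3s}$. By hypercontractivity and the Paley–Zygmund inequality, $|X(\xi+\sigma\mathfrak h)|$ exceeds half of this value with probability at least $c$. The Cameron–Martin theorem and the Cauchy–Schwarz inequality then give
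$$\mathbb P\big(|X|\ge c\sigma_0^n\ell^{-3s}\big)\ge c\exp\big(-C_R\,\sigma_0^2\,\ell^{-2\gamma_0}\big). \tag{4.5}$$
Put $\delta=C_1\sigma_0$, with $C_1$ large and independent of $\sigma_0$. By Proposition 2.1, for small $\ell$ the intersection of the event in (4.5) with $\mathcal G(\ell,\delta)$ still has probability at least half the right-hand side of (4.5).

*Step 3.* On this intersection, suppose that a solution satisfies $|v|\le\delta^{n+2}\ell^{-s}$ on $[1/2,1]$. Apply (4.2) with $a=\delta$ and $b=\delta^n$, and use (2.8). This gives $\mathscr Lv=f^n+O^*_\ell(\delta^{n+2}\ell^{-3s})$. Also $|J_\ell\mathscr Lv|=|(\mathscr LJ_\ell)v|\lesssim\delta^{n+2}\ell^{-3s}$. Hence $|X|\lesssim(C_1\sigma_0)^{n+2}\ell^{-3s}$, which contradicts $|X|\ge c\sigma_0^n\ell^{-3s}$ when $\sigma_0$ is small.

Fix such a $\sigma_0$ and set $M=\delta^{n+2}\ell^{-s}$. Since $2\gamma_0/s=4-d/s$, the claim follows. $\square$

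### 4.4. Proof of Lemmas

**Proof of Lemma 4.2.** Put $\mathfrak b=b\lambda^{-s}$, $\tau=\min\{t-t_0,\lambda^{2s}\}$ and $U_\mu=F_\mu[J_\mu\varphi]-F_\mu[J_\mu Z]$. Then
$$\mathscr Lv=E_\mu+U_\mu+R_\mu. \tag{4.6}$$

*Step 1. (Polynomial terms)* We have $J_\mu v=O_\mu(\mathfrak b\omega)$. So $u=J_\mu Z+\vartheta J_\mu v$ is $O_\mu(\mu^{-s}ar^\kappa\omega)$ for $\vartheta\in[0,1]$. Every term of $DF_\mu[u]$ has total degree between $2$ and $2N$ in $u$ and the noise. By Lemma 2.2,
$$DF_\mu[u]\ \text{ maps }\ O_\mu(B)\ \text{ to }\ O^*_\mu\big(a^2\mu^{-2s}r^\kappa\omega^{2N}B\big). \tag{4.7}$$
Integrating in $\vartheta$ gives
$$U_\mu=O^*_\mu\big(a^2\mathfrak b\,\mu^{-2s}r^\kappa\omega^{2N+1}\big). \tag{4.8}$$
Each term of $\mu H_\mu[J_\mu\varphi]$ is $O^*_\mu(\mu^{-3s}(ar^\kappa)^{2N+3}\omega^{4N+1})$. Since $(2N+2)\kappa\ge3s$,
$$\mu H_\mu[J_\mu\varphi]=O^*_\mu\big(a^{2N+3}\lambda^{-3s}r^\kappa\omega^{4N+1}\big),\qquad\text{and}\quad a^{2N+3}\lambda^{-3s}\le a^2\mathfrak b/\tau. \tag{4.9}$$

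*Step 2. (A rough bound)* By (4.6), (1.4) and (4.8), for $t-t_0\ge(N+2)\mu^{2s}$,
$$\mu\dot S_\mu R_\mu=-\mu\dot J_\mu v-\mu\dot S_\mu(E_\mu+U_\mu)=O_\mu(\mathfrak b\,\omega^{2N+1}). \tag{4.10}$$

*Step 3. (Absorption)* Let $Q$ be the smallest constant such that
$$|\mu\dot S_\mu R_\mu|_\mu\le Q\,\mathfrak b\,\mu^{2s}\tau^{-1}\omega^{j_1}\qquad\text{for }\mu\le\lambda,\ \ t-t_0\ge(N+2)\mu^{2s}.$$
It is finite, because tameness gives $|R_\mu|\le C_\varphi\omega$ uniformly in $\mu$. Insert this bound into (2.3) and use (4.7) and (4.9). For $t-t_0\ge3(N+2)\mu^{2s}$ we obtain
$$R_\mu=O^*_\mu\Big(a^2\mathfrak b\,\tau^{-1}r^\kappa\big(\omega^{4N+1}+Q\,\omega^{j_1+2N}\big)\Big). \tag{4.11}$$
We now bound the ratio
$$\frac{|\mu\dot S_\mu R_\mu|_\mu}{\mathfrak b\,\mu^{2s}\tau^{-1}\omega^{j_1}}$$
at a point $(t,x)$, in three cases.

- If $t\in I_\mu$ and $r^\kappa\omega^{2N}\le1$, it is $\lesssim1+a^2Q$, by (4.11) and Lemma 2.2.
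- If $t\notin I_\mu$, then $\mu^{2s}/\tau\ge1/N_1$. The ratio is $\lesssim1$ by (4.10).
- If $r^\kappa\omega^{2N}>1$, then $\mu^{2s}/\tau\ge r^{2s}\ge\omega^{-4Ns/\kappa}$. The ratio is $\lesssim1$ by (4.10) and the choice of $j_1$.

Thus $Q\le C(1+a^2Q)$, and so $Q\lesssim1$ if $a_0$ is small. Since $\tau\ge\mu^{2s}$ on $I_\mu$, the bound (4.2) follows from (4.6), (4.8) and (4.11).

*Step 4. (The cubic term)* Let $b=a$ and $\delta=a^5$. For $t-t_0\ge N_1\lambda^{2s}$, the bound (4.11) gives $\mu\dot S_\mu R_\mu=O_\mu(a^3\lambda^{-s}r^{2s}\omega^{j_1+2N})$. Inserting this into (2.3) once more, we get $R_\lambda=O^*_\lambda(a^5\lambda^{-3s}\omega^{j_2})$ for $t-t_0\ge2N_1\lambda^{2s}$.

The same bound holds for $E_\lambda$. It also holds for $U_\lambda+(J_\lambda v)^3$, since each of its terms contains either a factor $\delta$ or five factors $J_\lambda v$. This proves (4.3).

*Step 5. (Differences)* Put $\mathfrak e=\mathfrak d+\mathfrak b^{-1}\sup_I|v-\tilde v|$. By telescoping, the bounds (4.7)–(4.10) hold for differences with an extra factor $\mathfrak e$.

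Subtract the two versions of (2.3). The resulting equation for $R-\tilde R$ has the linear term $DF_\eta\dot S_\eta(R_\eta-\tilde R_\eta)$ and the sources $H_\eta-\tilde H_\eta$ and $(DF_\eta-D\tilde F_\eta)\dot S_\eta\tilde R_\eta$. By Step 3 for $\tilde R$, both sources are $O^*_\eta(\mathfrak e\,a^2\mathfrak b\,\tau^{-1}(\eta/\lambda)^\kappa/\eta)$. The argument of Step 3 now gives $Q\le C(\mathfrak e+a^2Q)$ for the difference, and (4.4) follows. $\square$

**Proof of Lemma 4.3.** Suppose the statement fails along a sequence $a\to0$. Put $\lambda_1=\lambda a^{-1/s}\le a^{1/s}$ and
$$u(z)=\lambda_1^s\,v(z_*+\lambda_1z),\qquad\mu=a^{1/s},\qquad\bar u=J_\mu u,\qquad\omega_1(x)=(1+\lambda_1|x|)^\nu.$$
Then $u$ is defined for $-1/a\le t\le0$, with $|u|\le\omega_1$ and $|u(0)|>1/4$.

Combine $v-J_\lambda v=\int_0^\lambda\dot S_\eta\mathscr Lv\,d\eta$ with (4.2), and apply $J_\lambda$ to (4.3). After rescaling, Lemma 2.2 gives
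$$|u-\bar u|+\big|\mathscr L\bar u+J_\mu(\bar u^3)\big|\lesssim a^2\omega_1^{j_2}\qquad\text{for }1-1/a\le t\le0.$$
In particular $\bar u$ and $\mathscr L\bar u$ are $O((1+|x|)^\theta)$, uniformly in $a$.

We have $\bar u=J_1\bar u+S_1\mathscr L\bar u$, and both kernels are integrable against $(1+|x|)^\theta$. Translations are continuous in this weighted $L^1$ space, so the functions $\bar u$ are locally equicontinuous. A subsequence converges locally uniformly on $(-\infty,0]\times\mathbb R^d$.

Since $\omega_1\to1$ and $\mu\to0$, the limit is bounded by one and solves $\mathscr Lu=-u^3$. Its modulus at the origin is at least $1/4$. This contradicts Theorem 3.1. $\square$

**Proof of Lemma 4.4.** Take a smooth Whitney partition of unity $(\chi_i)$ on $(t_0,t)$. We choose it so that $\chi_i$ lives on an interval of length comparable to $\mu_i^{2s}$, where $\mu_i^{2s}$ is a small fixed multiple of the distance from that interval to $\{t_0,t\}$. Each dyadic scale then occurs a bounded number of times.

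The functions $\psi_i(t',x')=\chi_i(t')\,p_{t-t'}(x-x')$ are supported in $I_{\mu_i}$ and satisfy $\int|\psi_i|_{\mu_i}\lesssim\mu_i^{2s}$. By Duhamel's formula and the continuity of $u$,
$$|u(t,x)-p_{t-t_0}*u(t_0)(x)|\le\sum_i\Big|\int\psi_i\,\mathscr Lu\Big|\lesssim B\sum_i(\mu_i/\lambda)^\kappa\lesssim B.\qquad\square$$

## Appendix A. Stochastic Estimates

### A.1. Norms on random kernels

Let $\mathbb M=\mathbb R\times\mathbb T^d_L$, and let $\mathrm D_e$, for $e\in\mathbb M$, be the Malliavin derivative. We use the Maurey–Pisier inequality [Pis86] together with Minkowski's inequality. For $p\ge2$ they give
$$\|X-\mathbb EX\|_p\le C\sqrt p\,\Big(\int_{\mathbb M}\|\mathrm D_eX\|_p^2\,de\Big)^{1/2}, \tag{A.1}$$
where $\|\cdot\|_p$ is the norm of $L^p(\mathbb P)$ and $C$ is absolute.

A random multilinear map $V$ is *stationary* if translating all its variables amounts to translating the noise. For such $V$ we define
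$$\|X\|_{\mu,p}=\|X\|_p+\sqrt p\,\mu^{-\bar d/2}\int_{\mathbb M}\|\mathrm D_eX\|_p\,de,\qquad\|V\|_{\mu,p,g}=\int\|V^{\mu,g}(0;y)\|_{\mu,p}\,w_\mu(y)\,dy.$$
For a deterministic translation invariant linear map $\Sigma$, put
$$\mathsf c_k(\Sigma)=\frac{\Sigma[x^k](0)}{k!},\qquad\Sigma^\sharp=\Sigma-\sum_{|k|<\theta}\mathsf c_k(\Sigma)\,\partial^k.$$
We write $e_\mu(z)$ for any function of the form $\mu^{-\bar d}\exp(-c|t|/\mu^{2s}-c|x|/\mu)$ with $c>0$. The index $g$ is always taken large enough, and it increases finitely many times.

**Lemma A.1.** *Let $\eta\le\mu\le1$ and $p\ge2$. The following bounds hold uniformly in $p$.*

1. *$\|V\|_{\mu,p,g'}\lesssim\|V\|_{\eta,p,g}$ for $g'\ge g$.*
2. *If $V\circ\dot S_\mu W$ denotes the insertion of $\dot S_\mu W$ into one argument of $V$, then $\|V\circ\dot S_\mu W\|_{\mu,p,g}\lesssim\mu^{2s-1}\|V\|_{\mu,2p,g}\|W\|_{\mu,2p,g}$.*
3. *$\|V-\mathbb EV\|_{\mu,p,g+d}\lesssim(\eta/\mu)^{\bar d/2}\|V\|_{\eta,p,g}$.*
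4. *$|\mathsf c_k(\Sigma)|\lesssim\eta^{|k|}\|\Sigma\|_{\eta,p,g}$ for $|k|<\theta$, and $\|\Sigma^\sharp\|_{\mu,p,g'}\lesssim(\eta/\mu)^\theta\|\Sigma\|_{\eta,p,g}$ for $g'$ large in terms of $g$.*

**Proof.** (1) We use the identity
$$\frac{1+\eta^2|\zeta|^2}{1+\mu^2|\zeta|^2}=\frac{\eta^2}{\mu^2}+\frac{1-\eta^2/\mu^2}{1+\mu^2|\zeta|^2}$$
and its analogue in time. They show that $P^g_\eta K^{g'}_\mu$ is a probability measure with uniform exponential moments at scale $\mu$. The kernel $V^{\mu,g'}$ is obtained by convolving $V^{\eta,g}$ with this measure in every variable. Now use stationarity, the submultiplicativity of $w_\mu$, and the inequalities $w_\mu\le w_\eta$ and $\|\cdot\|_{\mu,p}\le\|\cdot\|_{\eta,p}$.

(2) The smoothed kernel of the composition is
$$\int V^{\mu,g}(z;z',y)\,(P^{2g}_\mu\dot S_\mu)(z'-z'')\,W^{\mu,g}(z'';y')\,dz'\,dz''.$$
The Leibniz rule and Hölder's inequality give $\|XY\|_{\mu,p}\le\|X\|_{\mu,2p}\|Y\|_{\mu,2p}$. Moreover $\int|P^{2g}_\mu\dot S_\mu|\,w_\mu\lesssim\mu^{2s-1}$, because $\theta<2s$.

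(3) Put
$$\mathsf A_{\mu,g}=\iint\|\mathrm D_eV^{\mu,g}(0;y)\|_p\,w_\mu(y)\,de\,dy.$$
The proof of (1) gives
$$\mathsf A_{\mu,g+d}+\mathsf A_{\mu,g}\lesssim\mathsf A_{\eta,g}\le p^{-1/2}\eta^{\bar d/2}\|V\|_{\eta,p,g}.$$
This handles the part of the norm that contains the derivative. For the other part, write
$$V^{\mu,g+d}(0;y)=\iint\Psi_{y-y'}(z)\,V^{\mu,g}(z;z+y')\,dz\,dy',\qquad\Psi_y(z)=K^d_\mu(z)\prod_jK^d_\mu(y_j-z).$$
We have $\Psi_y(z)\lesssim e_\mu(z)\prod_je_\mu(y_j)$. Since $\mu\le1\le L$, the periodisation of $e_\mu$ has norm $\lesssim\mu^{-\bar d/2}$ in $L^2(\mathbb M)$. By stationarity,
$$\|\mathrm D_eV^{\mu,g}(z;z+y')\|_p=\|\mathrm D_{e-z}V^{\mu,g}(0;y')\|_p.$$
So (A.1) and Young's inequality $L^2*L^1\subset L^2$ on $\mathbb M$ yield
$$\int\big\|(V-\mathbb EV)^{\mu,g+d}(0;y)\big\|_p\,w_\mu(y)\,dy\lesssim\sqrt p\,\mu^{-\bar d/2}\mathsf A_{\mu,g}.$$

(4) We have $\Sigma[u](0)=\int\Sigma^{\eta,g}(0;z)\,P^{2g}_\eta u(z)\,dz$. The first claim follows from $|P^{2g}_\eta x^k|\lesssim\eta^{|k|}w_\eta$.

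For the second, let $u_y$ be $K^{2g'}_\mu(\cdot-y)$ minus its spatial Taylor polynomial at the origin of degree less than $\theta$. Then $(\Sigma^\sharp)^{\mu,g'}(0;y)=\Sigma[u_y](0)$. It therefore suffices to show that, for each derivative $\partial^l$ occurring in $P^{2g}_\eta$,
$$\eta^{|l|}\int|\partial^lu_y(z)|\,w_\mu(y)\,dy\lesssim(\eta/\mu)^\theta\,w_\eta(z).$$
We bound the left-hand side in three cases.

- If $|l|>\theta$, it is $\lesssim(\eta/\mu)^{|l|}w_\mu(z)$.
- If $|l|<\theta$ and $|z|\ge\mu$, it is $\lesssim(|z|/\mu)^\theta$.
- If $|l|<\theta$ and $|z|\le\mu$, it is $\lesssim(\eta/\mu)^{|l|}(|z|/\mu)^{\theta-|l|}$. This is Taylor's formula, since a time increment has order $2s>\theta$.

Each of these bounds is $\lesssim(\eta/\mu)^\theta w_\eta(z)$. $\square$

### A.2. Moment bounds

Put $\sigma_p(\mu)=\sqrt p\,\mu^{\gamma_0}+\mu^\beta$.

**Lemma A.2.** *For $m+n\le2N+1$ and $g$ large, uniformly in $\varepsilon$, $L$, $\mu\le1$ and $p\ge2$,*
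$$\|F^{m,n}_\mu\|_{\mu,p,g}+\mu\|\partial_\mu F^{m,n}_\mu\|_{\mu,p,g}\lesssim\mu^{(m-3)s}\sigma_p(\mu)^n.$$
*For fixed $\mu$ and $p$, the corresponding norms of $F-\tilde F$ tend to zero as $\varepsilon,\tilde\varepsilon\to0$.*

**Proof.** For $(m,n)=(0,1)$ the norm is $\lesssim\sqrt p\,\mu^{-\bar d/2}$, and $\bar d/2=3s-\gamma_0$. The cases $(1,0)$ and $(3,0)$ are immediate.

We induct on $m+n$ and then on $n$. By (2.1), $\partial_\mu F^{m,n}_\mu$ is a sum of terms $F^{m_1+1,n_1}_\mu\circ\dot S_\mu F^{m_2,n_2}_\mu$ with $m_1+m_2=m$ and $n_1+n_2=n$. Since $F^{1,0}=0$, both factors come earlier in the induction. Lemma A.1(2) therefore gives the bound on $\partial_\mu F^{m,n}_\mu$. It remains to integrate it in the scale.

*Fluctuations.* Here $n\ge1$, and $F^{m,n}_0$ is deterministic. For $\eta\le\mu$ we have $\sigma_p(\eta)\le(\eta/\mu)^\beta\sigma_p(\mu)$. By Lemma A.1(3),
$$\|F^{m,n}_\mu-\mathbb EF^{m,n}_\mu\|_{\mu,p,g}\lesssim\mu^{(m-3)s}\sigma_p(\mu)^n\int_0^\mu(\eta/\mu)^{ms+n\beta-\gamma_0}\,\frac{d\eta}\eta.$$
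The exponent is positive. For $n\ge2$ this follows from $2\beta>\gamma_0$. For $n=1$ we have $m\ge2$, and $\gamma_0<2s$.

*Expectations.* These vanish for odd $n$, by the symmetry $\xi\to-\xi$. So let $n$ be even and $m$ odd. The bound with $p=2$ gives
$$\|\mathbb E\,\partial_\eta F^{m,n}_\eta\|_{\eta,p,g}\lesssim\eta^{(m-3)s+n\beta-1}.$$
If $m\ge3$ and $(m,n)\ne(3,0)$, then $F^{m,n}_0=0$ and this bound is integrable at zero. We conclude by Lemma A.1(1).

If $m=1$, write $n=2i$ and $\Sigma_\mu=\mathbb EF^{1,2i}_\mu$. By (2.2) and the form of $F_0$,
$$\Sigma_\mu=\int_0^\mu\dot\Sigma_\eta^\sharp\,d\eta+\sum_{\substack{|k|<\theta\\(i,k)\notin\mathcal R}}\Big(\int_0^\mu\mathsf c_k(\dot\Sigma_\eta)\,d\eta\Big)\partial^k-\sum_{k:\,(i,k)\in\mathcal R}\Big(\int_\mu^1\mathsf c_k(\dot\Sigma_\eta)\,d\eta\Big)\partial^k.$$
By Lemma A.1(4), the first integrand has norm $\lesssim(\eta/\mu)^\theta\eta^{2i\beta-2s-1}$. This is integrable at zero because $\theta>2s-2\beta$.

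Also $|\mathsf c_k(\dot\Sigma_\eta)|\lesssim\eta^{2i\beta+|k|-2s-1}$. The number $2i\beta+|k|-2s$ is positive for $(i,k)\notin\mathcal R$ by (1.5), and negative for $(i,k)\in\mathcal R$. Since $\|\partial^k\|_{\mu,p,g}\lesssim\mu^{-|k|}$, all three terms have norm $\lesssim\mu^{2i\beta-2s}$. This completes the induction.

*Convergence.* The claim holds for $F^{0,1}$, because the mollified kernels $K^g_\mu$ converge in $L^1\cap L^2$. It passes to $\partial_\mu F^{m,n}_\mu$ by bilinearity. It then passes to $F^{m,n}_\mu$ by dominated convergence in the integrals above. $\square$

**Proof of Proposition 2.1.** The bound for $n=0$ is contained in Lemma A.2. Let $n\ge1$.

Put $\mu_j=2^{-j}$ for $j\ge1$, and cover $\mathbb R^{1+d}$ by a lattice of parabolic blocks of size $\mu_j$. Take $\mu\in[\mu_j,2\mu_j]$ and $z$ in the block with centre $z_0$. Write $F_\mu=F_{\mu_j}+\int_{\mu_j}^\mu\partial_\eta F_\eta\,d\eta$. The proof of Lemma A.1(1), together with $K^d_\mu\lesssim e_\mu$, gives
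$$[F^{m,n}_\mu]_{\mu,g+d}(z)\lesssim\int e_{\mu_j}(z_0-z')\Big([F^{m,n}_{\mu_j}]_{\mu_j,g}(z')+\int_{\mu_j}^{2\mu_j}[\partial_\eta F^{m,n}_\eta]_{\eta,g}(z')\,d\eta\Big)dz'.$$
The right-hand side depends only on $j$ and $z_0$. By Minkowski's inequality and Lemma A.2, its $L^p$ norm is $\lesssim\mu_j^{(m-3)s}\sigma_p(\mu_j)^n$.

Rename $g+d$ as $g$. Let $\mathfrak N$ be the supremum over $\mu$ and $z$ of the ratio of the two sides of (2.5). Summing over blocks and scales, for $p\ge(\bar d+1)/\nu_0$ we get
$$\mathbb E\,\mathfrak N^p\le C^p\sum_{j\ge1}\mu_j^{-\bar d}\Big(\frac{\sigma_p(\mu_j)}{\delta\,h_\ell(\mu_j)}\Big)^{np}. \tag{A.2}$$
Take $p=c\,\delta^2\ell^{-2\gamma'}$. For $\ell\le\ell_0(\delta)$ and $\mu\le1$, the inequalities $\gamma<\beta<\gamma'\le\gamma_0$ imply
$$\sigma_p(\mu)\le2\sqrt c\;\delta\,h_\ell(\mu)\,\min\{1,\mu/\ell\}^{\beta-\gamma}.$$
For small $c$, the right-hand side of (A.2) is therefore $\lesssim\ell^{-\bar d}e^{-p}$. Markov's inequality gives the tail bound.

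For the last claim, apply the same estimate to $F-\tilde F$ with a fixed large $p$. Each term of the resulting sum tends to zero by Lemma A.2, and the sum is dominated as in (A.2). Hence $\mathbb E\,\mathfrak d^p\to0$. $\square$
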